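\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{theo}{Theorem}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\q}{{\bf q}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\mean}{\operatorname{mean}}

\title[A counterexample to a conjecture of Branson]
{Polyakov formulas, polygon integrals and a counterexample to Branson's conjecture on determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
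Let $D$ be the Dirac operator of a metric on the sphere $S^n$ of even dimension. Branson conjectured that the round metric maximizes $(-1)^{n/2}\log\det D^2$ among the conformal metrics of the same volume. This is true for $n=2,4,6$. We prove that it is false for all sufficiently large even $n$. In these dimensions, the determinant at fixed volume is unbounded from above and from below in every conformal class on every closed spin manifold. On spheres, there are counterexamples whose distance from the round metric, in any fixed $C^\ell$-norm, is exponentially small in $n$. The proofs rest on a Polyakov formula which holds in all even dimensions and takes the form of a sum over closed polygons. The companion conjecture for the conformal Laplacian is not decided here.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Conformally covariant differential operators give rise to scalar curvature quantities with remarkable transformation laws. The best known examples are the GJMS-operators and Branson's $Q$-curvatures \cite{GJMS,B95}, whose analogs on hypersurfaces were studied by Juhl and {\O}rsted \cite{JO}. Both $Q$-curvature and its boundary version due to Chang and Qing were found in the search for {\em Polyakov formulas}, i.e., formulas for the conformal variation of functional determinants (see \cite{BO91,CQ} and \cite[Section 12]{JO}). Those formulas were meant to solve an extremal problem, and that problem is the subject of this paper.

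Let $(M^n,g)$ be a closed Riemannian spin manifold of even dimension $n=2m$ with Dirac operator $D_g$. The sum $\zeta_g(s)=\sum|\lambda|^{-2s}$ over the non-zero eigenvalues of $D_g$ continues meromorphically to $\C$, and one defines $\log\det D_g^2=-\zeta_g'(0)$. The determinant of the conformal Laplacian $Y_g$ is defined in the same way. We set
$$
   F(g)=(-1)^{m}\log\det D_g^2 .
$$

On $S^2$, the Polyakov formula \cite{Pol} and Onofri's inequality \cite{On,OPS} show that both determinants are extremal at the round metric $g_0$. Branson, Chang and Yang \cite{BCY} obtained the corresponding result on $S^4$ from the formula of Branson and {\O}rsted \cite{BO91} and Beckner's inequality \cite{Be}. Branson \cite{B95} settled the case of $S^6$ and proposed the following general pattern.

\begin{conj}[Branson]
Let $n$ be even. Among the metrics $g$ on $S^n$ which are conformal to $g_0$ and have the same volume,
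\begin{itemize}
\item[(a)] $(-1)^{n/2}\log\det Y_g$ is minimal at $g_0$,
\item[(b)] $(-1)^{n/2}\log\det D_g^2$ is maximal at $g_0$.
\end{itemize}
The extrema are attained only at the images of $g_0$ under conformal diffeomorphisms.
\end{conj}

The second variation at $g_0$ has the predicted sign in all dimensions. This was shown by M{\o}ller \cite{Mo}, even for non-conformal variations; see also M{\o}ller and {\O}rsted \cite{MO}. To our knowledge, both parts of the conjecture have been open for all $n\ge8$. One difficulty is that the proofs for $n\le6$ start from explicit heat coefficients, whose complexity grows quickly with $n$.

Our first main result disproves part (b). In high dimensions, the extremal problem for the Dirac operator has no solution on any manifold.

\begin{theo}[\bf Unboundedness]\label{T1}
There is $n_0\in\N$ with the following property. For every even $n\ge n_0$ and every closed Riemannian spin manifold $(M^n,g)$, it holds
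$$
   \sup_\varphi\,\log\det D^2_{e^{2\varphi}g}=+\infty \quad\mbox{and}\quad
   \inf_\varphi\,\log\det D^2_{e^{2\varphi}g}=-\infty .
$$
Here $\varphi$ runs through the smooth functions with $vol(e^{2\varphi}g)=vol(g)$ and $|\varphi|\le e^{-n/10}$.
\end{theo}

The closest earlier result that we know is due to Gursky and Malchiodi \cite{GM}. They proved two-sided unboundedness in dimension four for the determinant of the Paneitz operator and for Cheeger's half-torsion. These functionals are not covered by the conjecture.

One might try to save the conjecture by a curvature assumption. The next result excludes this.

\begin{theo}[\bf Counterexamples near the round metric]\label{T2}
Let $\ell\in\N$. For all sufficiently large even $n$, there is $\varphi\in C^\infty(S^n)$ so that $g=e^{2\varphi}g_0$ has the volume of the unit sphere $(S^n,g_0)$,
$$
   \|\varphi\|_{C^\ell(g_0)}\le e^{-n/10} \quad\mbox{and}\quad F(g)>F(g_0).
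$$
In particular, for $\ell\ge2$ the sectional curvatures of $g$ are $1+O(e^{-n/10})$.
\end{theo}

Both results come from a Polyakov formula which can be analyzed uniformly in $n$. On a torus, it reads as follows.

\begin{theo}[\bf Polygon formula]\label{T3}
Let $(M^{2m},g)$ be a flat torus with a spin structure without harmonic spinors. Let $v=\sum_q\hat v(q)e^{iq\cdot x}$ be a real trigonometric polynomial with $|v|<1$. Then
$$
   F((1+v)^2g)-F(g)=\frac{2\,vol(g)}{(2\pi)^m\,m!}\sum_{j\ge2}\frac{(-1)^j}{j}
   \sum_{q_1+\dots+q_j=0}\hat v(q_1)\cdots\hat v(q_j)\,J(q_1,\dots,q_j),
$$
where $J$ is the homogeneous polynomial of degree $n$ given by \eqref{edges} and \eqref{Feynman}.
\end{theo}

We briefly explain how this formula produces counterexamples. The vectors $q_1,\dots,q_j$ are the edges of a closed polygon. If the polygon lies in a ball of radius $R$, then $|J|\le(4n)^jR^n$. For large $n$, we can therefore balance the amplitudes $\hat v(q)$ against the radii so that a single class of polygons dominates the sum. We take for $v$ a sum of four plane waves with almost parallel but linearly independent frequencies, and we arrange that certain octagons dominate. Their total contribution is a square, whose sign is opposite to that of the quadratic term. The opposite sign comes from a Clifford element of degree three.

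Several ingredients are classical: Seeley's symbol calculus \cite{Se}, Feynman parameters and Laplace's method. The complex null vectors in Section \ref{octagons} are familiar from Faddeev's scattering theory \cite{Fa}. The cancellation \eqref{null} is a form of the well-known absence of backscattering for massless Dirac particles \cite{ANS}.

We stress two limitations. Part (a) of the conjecture remains open for $n\ge8$, and we have not computed a value of $n_0$.

The paper is organized as follows. Section \ref{Polyakov} expands the conformal variation of $F$ and proves Theorem \ref{T3}. Section \ref{polygons} contains the estimate and the asymptotics of the polygon integrals $J$. In Section \ref{octagons}, we evaluate the sum over octagons, and in Section \ref{test} we construct the test functions. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{unbounded} and \ref{near}. The last two sections contain comments and a comparison with known low-dimensional formulas.

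\section{General notation}\label{notation}

Throughout, $n=2m$ is even. The symbol $[h^r]$ extracts the coefficient of $h^r$ from a formal power series. On $\C^n$, the dot denotes the complex bilinear scalar product and $|\cdot|$ the Hermitian norm. The mean value of a periodic function is denoted by $\mean$. We regard $\R^4$ as a subspace of $\R^n$ for all $n\ge4$.

Let $\gamma$ be the linear map from $\R^n$ to the Hermitian matrices of size $2^m$ with $\gamma(\xi)^2=|\xi|^2$. We extend it complex linearly. Then $\|\gamma(k)\|\le\sqrt2\,|k|$ for $k\in\C^n$, and $\|a-i\gamma(\xi)\|^2=a^2+|\xi|^2$ for real $a$ and $\xi$. The flat Dirac operator is $D=\gamma(-i\nabla)$.

We write $\tau=2^{-m}\tr$. The value of $\tau$ on a product $\gamma(k_1)\cdots\gamma(k_j)$ is a polynomial in the scalar products of the $k_l$ which does not depend on $n$. We identify the Clifford algebra with the exterior algebra as a vector space. The {\em reversion} $T\mapsto\tilde T$ is the linear anti-automorphism which fixes vectors. It acts by $-1$ in degree three.

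Let $U(g)$ be the coefficient of $t^0$ in the expansion of the pointwise trace of the heat kernel of $D_g^2$. In local coordinates, we write $U(g)\,dvol_g=u(g)\,dx$. It is well-known \cite{Gi} that $u(g)$ is a universal polynomial in the derivatives of the $g_{ab}$. Its coefficients are smooth functions of the $g_{ab}$, and each monomial contains exactly $n$ derivatives.

\section{The Polyakov formula}\label{Polyakov}

For a positive function $w$, the Dirac operator satisfies
\begin{equation}\label{cov}
   D_{w^2g}=w^{-\frac{n+1}2}\circ D_g\circ w^{\frac{n-1}2}.
\end{equation}
For a smooth path $g_t=w_t^2g$, it follows that $\partial_t\zeta_{g_t}(s)=2s\operatorname{Tr}(\dot w_tw_t^{-1}|D_{g_t}|^{-2s})$, where the kernel is omitted. This gives the following standard facts \cite{BO91,B95}. The number $\zeta_g(0)$ is conformally invariant, and
\begin{equation}\label{variation}
   \frac{d}{dt}\log\det D^2_{g_t}
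   =-2\int_M\frac{\dot w_t}{w_t}\Big(U(g_t)-\sum_a|\psi_a|^2\Big)dvol_{g_t},
\end{equation}
where the $\psi_a$ form an orthonormal basis of $\ker D_{g_t}$. In particular, for $c\in\R$,
\begin{equation}\label{scale}
   \log\det D^2_{e^{2c}g}=\log\det D^2_g-2c\,\zeta_g(0).
\end{equation}

Next, we expand the integrand of \eqref{variation} for conformally flat metrics. For $k_1,\dots,k_j\in\C^n$, we define
\begin{equation}\label{J-def}
   J[k_1,\dots,k_j]=(-1)^m\frac{m!}{\pi^m}\int_{\R^n}[h^n]\,
   \tau\Big(\prod_{l=1}^j\big(1+i\gamma(\xi+hk_l)\big)^{-1}\Big)d\xi .
\end{equation}
All products are ordered from left to right. The integrand is $O(|\xi|^{-n-j})$, and $J$ is a homogeneous polynomial of degree $n$. For $\q=(q_1,\dots,q_j)$, we set
\begin{equation}\label{edges}
   J(\q)=J[k_1,\dots,k_j] \quad\mbox{with}\quad k_l=q_{l+1}+\dots+q_j .
\end{equation}
Let $\J_j$ be the multilinear differential operator with constant coefficients and symbol $J$:
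$$
   \J_j(e^{iq_1\cdot x},\dots,e^{iq_j\cdot x})=J(\q)\,e^{i(q_1+\dots+q_j)\cdot x}.
$$

\begin{prop}\label{series}
Let $f_1$ and $f$ be smooth real functions on an open subset of $\R^n$ with $|f|<1$. Let $w=1+f$ and $\kappa_n=2/((2\pi)^mm!)$. Then
\begin{equation}\label{density}
   -2(-1)^m\,\frac{f_1}{w}\,u(w^2dx^2)=\kappa_n\sum_{j\ge1}(-1)^j\J_j(f_1,f,\dots,f).
\end{equation}
The series converges locally uniformly in $x$ and in any smooth parameters.
\end{prop}

\begin{proof}
By \eqref{cov}, the Dirac operator of $w^2dx^2$ is conjugate by a scalar function to $B=D\circ w^{-1}$. This conjugation does not change the heat kernel density on the diagonal. Let $b_n(x,\xi,\mu)$ be the component of degree $-2-n$ in the symbol of the parametrix of $\mu^2+B^2$. It is the Laplace transform at $\mu^2$ of the corresponding component $e_n(x,\xi,t)$ of the heat symbol \cite{Se,Gi}. For every $t>0$, it holds $u=(2\pi)^{-n}\int\tr e_n(x,\xi,t)\,d\xi$. Hence
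$$
   u=(2\pi)^{-n}\int\tr b_n(x,\xi,1)\,d\xi .
$$
Now we use the identities
$$
   \frac{\mu^2}{\mu^2+B^2}=\frac\mu2\Big(\frac1{\mu+iB}+\frac1{\mu-iB}\Big),\qquad
   (\mu+iB)^{-1}=w\circ(\mu w+iD)^{-1}.
$$
The chirality operator conjugates $B$ to $-B$, so the two summands have the same trace. It follows that
$$
   u=(2\pi)^{-n}\,w\int\tr r_n(x,\xi)\,d\xi ,
$$
where the $r_l$ are the components of the symbol of the parametrix of $\mu w+iD$ at $\mu=1$. They are determined by
$$
   (w+i\gamma(\xi)+ihD)\sum_{l\ge0}h^lr_l=1 .
$$

We replace $f$ by $zf$ with $z\in\C$. Then $r_n$ is holomorphic for $|zf(x)|<1$, since $1+zf(x)$ has positive real part there. On compact subsets, it is uniformly $O((1+|\xi|)^{-n-1})$. So we may integrate its Taylor series in $z$ term by term and set $z=1$. This series is
$$
   \sum_{j\ge1}(-z)^{j-1}[h^n]\,S(fS)^{j-1}(1),\qquad S=(1+i\gamma(\xi)+ihD)^{-1}.
$$
The operator $S$ acts on $e^{ik\cdot x}$ by the matrix $(1+i\gamma(\xi+hk))^{-1}$. Comparing with \eqref{J-def} and \eqref{edges} gives the assertion.
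\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We apply \eqref{variation} to $w_t=1+tv$ and \eqref{density} to $f_1=v$, $f=tv$. Integration over $t\in[0,1]$ gives the factor $1/j$. Integration over $M$ selects the sequences with $q_1+\dots+q_j=0$. The term $j=1$ vanishes since $J(0)=0$.
\end{proof}

If $q_1+\dots+q_j=0$, we call $\q$ a {\em closed polygon}. Since $J$ is even, it then holds
$$
   J(\q)=J[q_1,\,q_1+q_2,\,\dots,\,q_1+\dots+q_j].
$$
These partial sums are the {\em vertices} of $\q$.

\section{Polygon integrals}\label{polygons}

Let $j\ge2$ and $\Sigma=\{y\in\R^j\,|\,y_l\ge0,\ \sum y_l=1\}$. We use the measure $dy=dy_1\cdots dy_{j-1}$ of total mass $1/(j-1)!$. Let
$$
   k_y=\sum_ly_lk_l,\qquad V(y)=\sum_ly_l\,(k_l-k_y)\cdot(k_l-k_y).
$$
For $\xi\in\R^n$, we introduce the unitary matrix $\Omega=(1-i\gamma(\xi))/\sqrt{1+|\xi|^2}$ and set
$$
   M_r(\xi,y)=[h^r]\,\tau\Big(\prod_{l=1}^j\big(\Omega-ih\gamma(k_l-k_y)\big)\Big).
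$$
Finally, let $\E$ be the expectation for the probability measure on $\R^n$ which is proportional to $(1+|\xi|^2)^{-m-j/2}d\xi$. We recall that
\begin{equation}\label{beta}
   \int_{\R^n}(1+|\xi|^2)^{-m-a}d\xi=\pi^m\frac{\Gamma(a)}{\Gamma(m+a)},\quad a>0.
\end{equation}

\begin{lem}\label{Fey}
It holds
\begin{equation}\label{Feynman}
   J[k_1,\dots,k_j]=\sum_{0\le2r\le\min(j,n)}(-1)^rc_{j,r}\int_\Sigma V(y)^{m-r}\,\E[M_{2r}(\cdot,y)]\,dy
\end{equation}
with
$$
   c_{j,r}=\frac{\Gamma(m-r+j)}{\Gamma(m-r+1)}\cdot\frac{m!\,\Gamma(j/2)}{\Gamma(m+j/2)} .
$$
In particular, $J[k_1,\dots,k_j]$ is invariant under simultaneous translations of the $k_l$. For closed polygons, $J(\q)$ is invariant under cyclic permutations.
\end{lem}

\begin{proof}
Both sides are polynomials, so we may assume that the $k_l$ are real. We write $(1+i\gamma(\eta))^{-1}=(1-i\gamma(\eta))/(1+|\eta|^2)$ and combine the denominators by Feynman's formula
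$$
   \prod_l(1+|\xi+hk_l|^2)^{-1}=(j-1)!\int_\Sigma\big(1+|\xi+hk_y|^2+h^2V(y)\big)^{-j}dy .
$$
For fixed $y$, we replace $\xi$ by $\xi-hk_y$. This changes the coefficient of $h^n$ by divergences of vector fields which are $O(|\xi|^{-n-j+1})$. So it does not change the integral over $\xi$. With $X=1+|\xi|^2$, the numerator becomes $\sum_rh^rX^{(j-r)/2}M_r$. Moreover,
$$
   (j-1)!\,[h^{2m-2r}](X+h^2V)^{-j}=(-1)^{m-r}\frac{\Gamma(m-r+j)}{\Gamma(m-r+1)}V^{m-r}X^{-j-m+r}.
$$
In every product, the total power of $X$ is $-m-j/2$. Now \eqref{beta} implies \eqref{Feynman}. The invariance under translations is evident from this formula, and the cyclic invariance follows from that of the trace in \eqref{J-def}.
\end{proof}

\begin{lem}[\bf Upper bound]\label{bound}
If $k_1,\dots,k_j\in\C^n$ lie in a ball of radius $R$, then
$$
   |J[k_1,\dots,k_j]|\le(4n)^jR^n .
$$
\end{lem}

\begin{proof}
It holds $|V|\le\sum y_l|k_l-k_y|^2\le R^2$ and $\|\gamma(k_l-k_y)\|\le3R$. Hence $|M_{2r}|\le\binom j{2r}(3R)^{2r}$. The second factor in $c_{j,r}$ is at most $1$, so that
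$$
   \frac{c_{j,r}}{(j-1)!}\le\binom{m+j-1}{j-1}\le(m+1)^{j-1}\le n^j .
$$
The claim follows from \eqref{Feynman} and $\sum_r\binom j{2r}3^{2r}\le4^j$.
\end{proof}

\begin{lem}[\bf Asymptotics]\label{asymp}
Let $j\ge2$ be even and let $k_1,\dots,k_j\in\R^4$ be independent of $n$. Assume that two of these points are $z$ and $-z$, where $|z|=1$, and that the other $j-2$ points have norm less than $1$. Let $e$ be a real unit vector orthogonal to $\R^4$. Then
$$
   \lim_{m\to\infty}m^{\frac{j-3}2}J[k_1,\dots,k_j]=\frac{\sqrt\pi}2\,\Gamma\Big(\frac j2\Big)\,
   \frac{\tau\big(\gamma(k_1+ie)\cdots\gamma(k_j+ie)\big)}{\prod'_l(1-|k_l|^2)},
$$
where the prime indicates that the two points $\pm z$ are omitted.
\end{lem}

\begin{proof}
We consider the three ingredients of \eqref{Feynman} separately. First, it holds $c_{j,r}\sim\Gamma(j/2)\,m^{j/2}$.

Secondly, we decompose $\xi=\xi'+\xi''$ with $\xi'\in\R^4$ and $\xi''\perp\R^4$, and set $e_\xi=\xi''/|\xi''|$. By \eqref{beta} and rotational symmetry,
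$$
   \E\,\|\Omega+i\gamma(e_\xi)\|^2\le2\,\E\,\frac{1+|\xi'|^2}{1+|\xi|^2}\le2\Big(\frac j{n+j}+\frac4n\Big).
$$
So we may replace $\Omega$ by $-i\gamma(e_\xi)$ in the limit. The resulting trace depends neither on $\xi$ nor on $n$. Thus, uniformly in $y$,
\begin{equation}\label{M-lim}
   \E[M_{2r}(\cdot,y)]\to(-i)^j\,[h^{2r}]\,\tau\Big(\prod_l\gamma\big(e+h(k_l-k_y)\big)\Big).
\end{equation}

Thirdly, let $y_\pm$ be the weights of $\pm z$. We use $\beta=y_+-y_-$ and the other $j-2$ weights as coordinates on $\Sigma$. Then $dy=\frac12d\beta\prod'dy_l$ and
$$
   V=1-{\sum}'y_l(1-|k_l|^2)-\Big|\beta z+{\sum}'y_lk_l\Big|^2 .
$$
It follows that $0\le V\le1-c(\beta^2+\sum'y_l)$ for some $c>0$. We rescale $\beta$ by $m^{-1/2}$ and the other coordinates by $m^{-1}$. Dominated convergence shows that the measures $m^{j-3/2}V^{m-r}dy$ converge weakly to a point mass at $y_+=y_-=\frac12$ of weight
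$$
   \frac{\sqrt\pi}2\,{\prod}'(1-|k_l|^2)^{-1}.
$$
At this point, $k_y=0$.

Finally, the trace in \eqref{M-lim} is even in $e$, and hence even in $h$. Therefore, summing over $r$ with the signs $(-1)^r$ amounts to setting $h=i$. The result is $\tau(\prod\gamma(k_l-ie))=\tau(\prod\gamma(k_l+ie))$.
\end{proof}

The simplest polygon integral can be evaluated exactly.

\begin{example}\label{two-gon}
For $j=2$, it holds $c_{2,0}=m+1$, $c_{2,1}=m$, $\E[M_0]=\frac2{m+1}-1$ and $M_2=V=y_1y_2|k_1-k_2|^2$. Hence, for $p\in\R^n$,
\begin{equation}\label{J2}
   J(p,-p)=-(n-1)\frac{m!^2}{(n+1)!}\,|p|^n .
\end{equation}
\end{example}

The negative sign in \eqref{J2} is the one predicted by the conjecture.

\section{A sum over octagons}\label{octagons}

Let $p_1,\dots,p_4$ be a basis of $\R^4$ with $|p_1+\dots+p_4|=2$. For a non-empty proper subset $I\subset\{1,2,3,4\}$, we set
$$
   d_I=\sum_{a\in I,\ b\notin I}p_a\cdot p_b .
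$$
In this section, we assume that all $d_I$ are positive. We define
$$
   \Theta=\sum_{\pi\in S_4}\frac{\sgn(\pi)}{d_\pi},\qquad
   d_\pi=d_{\{\pi_1\}}\,d_{\{\pi_1,\pi_2\}}\,d_{\{\pi_1,\pi_2,\pi_3\}} .
$$
Let $\Oc$ be the set of all cyclic permutations of the closed polygons
\begin{equation}\label{oct}
   (p_{\pi_1},\dots,p_{\pi_4},-p_{\pi'_4},\dots,-p_{\pi'_1}),\qquad\pi,\pi'\in S_4 .
\end{equation}

\begin{prop}\label{sign}
The vertices of each $\q\in\Oc$ lie in a ball of radius $1$, and
$$
   \lim_{m\to\infty}m^{5/2}\cdot\frac18\sum_{\q\in\Oc}J(\q)=A,\qquad
   A=\frac{3\sqrt\pi}2\,\det(p_1,\dots,p_4)^2\,\Theta^2 .
$$
\end{prop}

\begin{proof}
By cyclic invariance, the factor $\frac18$ reduces the sum to the polygons \eqref{oct}. Let $z=\frac12(p_1+\dots+p_4)$ and $l_s^\pi=-z+p_{\pi_1}+\dots+p_{\pi_s}$. After a translation, the vertices of \eqref{oct} are, in cyclic order,
$$
   -z,\ l_1^\pi,\ l_2^\pi,\ l_3^\pi,\ z,\ l_3^{\pi'},\ l_2^{\pi'},\ l_1^{\pi'} .
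$$
It holds $1-|l_s^\pi|^2=d_{\{\pi_1,\dots,\pi_s\}}>0$ for $s=1,2,3$. This proves the first claim and shows that Lemma \ref{asymp} applies. With $\nu_\pm=\pm z+ie$, it gives the limit
\begin{equation}\label{trace}
   3\sqrt\pi\;\tau\big(\gamma(\nu_-)\,T\,\gamma(\nu_+)\,\tilde T\big),\qquad
   T=\sum_\pi\frac{\gamma(l_1^\pi+ie)\gamma(l_2^\pi+ie)\gamma(l_3^\pi+ie)}{d_\pi}.
\end{equation}

We determine the structure of $T$. It is a sum of elements of degree one and three in the Clifford algebra of $\R^4\oplus\R e$. Let $\sigma$ be the automorphism of this algebra which is $-1$ on $\R^4$ and fixes $e$. Reversing the order of $\pi$ replaces $l_s^\pi$ by $-l^\pi_{4-s}$ and preserves $d_\pi$. Hence $T=\sigma(\tilde T)$. This relation excludes components in $\R^4$ and in $e\wedge\Lambda^2\R^4$. Therefore,
$$
   T=\alpha\gamma(e)+T_3,\qquad T_3=\sum_\pi\frac{l_1^\pi\wedge l_2^\pi\wedge l_3^\pi}{d_\pi},
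$$
with some $\alpha\in\C$. Note that $T_3$ is real.

The vectors $\nu_\pm$ are null, and $z$ and $e$ lie in their span. Hence
\begin{equation}\label{null}
   \gamma(\nu_-)\gamma(e)\gamma(\nu_+)=\gamma(\nu_-)\gamma(z)\gamma(\nu_+)=0 .
\end{equation}
We complete $z$ to an orthonormal basis $z,f_1,f_2,f_3$ of $\R^4$ and set $\omega=\gamma(f_1)\gamma(f_2)\gamma(f_3)$. Then $T_3=C\omega+\gamma(z)T_2$, where $C\in\R$ and $T_2$ is a $2$-vector in the span of the $f_a$. The element $T_2$ commutes with $\gamma(\nu_\pm)$. So \eqref{null} yields
$$
   \gamma(\nu_-)T\gamma(\nu_+)=C\gamma(\nu_-)\omega\gamma(\nu_+),\qquad
   \gamma(\nu_+)\tilde T\gamma(\nu_-)=C\gamma(\nu_+)\tilde\omega\gamma(\nu_-).
$$
Now $\omega$ anticommutes with $\gamma(\nu_+)$ and $\omega\tilde\omega=1$. Thus the trace in \eqref{trace} equals
$$
   C^2\,\tau\big(\gamma(\nu_-)\,\omega\,\gamma(\nu_+)\,\tilde\omega\big)=-C^2\,\nu_-\cdot\nu_+=2C^2 .
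$$

It remains to find $C$. It holds $z\wedge T_3=C\,z\wedge f_1\wedge f_2\wedge f_3$ and
$$
   z\wedge l_1^\pi\wedge l_2^\pi\wedge l_3^\pi=z\wedge p_{\pi_1}\wedge p_{\pi_2}\wedge p_{\pi_3}
   =-\tfrac12\sgn(\pi)\,p_1\wedge p_2\wedge p_3\wedge p_4 .
$$
Hence $4C^2=\det(p_1,\dots,p_4)^2\,\Theta^2$, and the proof is complete.
\end{proof}

\begin{lem}\label{generic}
As a rational function of the six variables $s_{ab}=p_a\cdot p_b$, $a<b$, the sum $\Theta$ does not vanish identically.
\end{lem}

\begin{proof}
We abbreviate $d_a=d_{\{a\}}$ and note that $d_I=d_{I^c}$. The eight terms of $\Theta$ which contain the factor $d_{\{1,2\}}=s_{13}+s_{14}+s_{23}+s_{24}$ add up to
$$
   \frac2{d_{\{1,2\}}}\Big(\frac1{d_1}-\frac1{d_2}\Big)\Big(\frac1{d_4}-\frac1{d_3}\Big).
$$
The linear forms
$$
   d_1-d_2=s_{13}+s_{14}-s_{23}-s_{24},\qquad d_3-d_4=s_{13}+s_{23}-s_{14}-s_{24}
$$
are not multiples of $d_{\{1,2\}}$. Neither are $d_1,\dots,d_4$, $d_{\{1,3\}}$ and $d_{\{1,4\}}$. Hence $\Theta$ has a pole along $d_{\{1,2\}}=0$.
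\end{proof}

\section{The test functions}\label{test}

We fix
$$
   (a_1,a_2,a_3,a_4)=\tfrac1{79}(17,18,20,24).
$$
The only $N\in\N_0^4$ with $\sum N_ba_b=1$ is $N=(1,1,1,1)$. Indeed, $3\cdot24<79<5\cdot17$ forces $\sum N_b=4$. Then $N_1+2N_2+4N_3+8N_4=15$, and the binary expansion is the only way to write $15$ as a sum of four powers of $2$. For all other $N$, the number $s=\sum N_ba_b$ satisfies $|s-1|\ge1/79$. We fix $c\in(0,1)$ so that
\begin{equation}\label{gap}
   s-1-\log s\ge c(1+s)\quad\mbox{for all $s>0$ with $|s-1|\ge1/79$}.
\end{equation}

\begin{lem}\label{choice}
There is a basis $p_1,\dots,p_4$ of $\R^4$ with $|p_1+\dots+p_4|=2$ and the following properties.
\begin{itemize}
\item[(i)] All $d_I$ are positive, and $\Theta\ne0$.
\item[(ii)] $|p_b|\le2(1+c)a_b$ for $b=1,\dots,4$.
\item[(iii)] If a closed polygon $\q\notin\Oc$ is a permutation of the eight vectors $\pm p_b$, then its vertices lie in a ball of radius $4/5$.
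\end{itemize}
\end{lem}

\begin{proof}
We first consider the parallel vectors $p_b=2a_be_1$. They satisfy $d_I>0$, and (ii) holds with strict inequalities. The difference of two vertices of a polygon in (iii) is a sum of cyclically consecutive edges. Unless these are exactly the four positive or the four negative edges, the sum has norm at most $2-2a_1<8/5$. So (iii) also holds with room to spare. Therefore, these conditions persist for all nearby quadruples.

The nearby quadruples which are bases form a non-empty open set, and their scalar products $s_{ab}$ fill an open subset of $\R^6$. By Lemma \ref{generic}, we can achieve $\Theta\ne0$. Since $\Theta$ is homogeneous, a rescaling by a factor close to $1$ restores the normalization.
\end{proof}

From now on, such a basis is fixed. It does not depend on $n$, and the constant $A$ of Proposition \ref{sign} is {\em positive}. For $\theta\in(\R/2\pi{\mathbb Z})^4$, we define the periodic function
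\begin{equation}\label{v-def}
   v_\theta(x)=\sum_{b=1}^42e^{-ma_b}\cos(p_b\cdot x+\theta_b),\qquad|v_\theta|\le8e^{-17n/158}.
\end{equation}

Let $\W$ be the set of non-empty closed polygons with edges in $\{\pm p_b\}$. By linear independence, any $\q\in\W$ contains $p_b$ and $-p_b$ the same number $N_b$ of times. We set
$$
   j=j(\q)=2\sum N_b,\qquad s=s(\q)=\sum N_ba_b .
$$
Then $j<10s$, and the product of the Fourier coefficients of $v_\theta$ along $\q$ equals $e^{-ns}$.

A closed curve of length $\lambda$ lies in a ball of radius $\lambda/4$; it suffices to take as center the midpoint of two points which bisect the length. Together with Proposition \ref{sign} and Lemma \ref{choice}, this shows that the vertices of $\q\in\W$ lie in a ball of radius
$$
   R=R(\q)=\begin{cases}1&\mbox{if $\q\in\Oc$},\\ 4/5&\mbox{if $\q\notin\Oc$ and $s=1$},\\ (1+c)s&\mbox{if $s\ne1$}.\end{cases}
$$
In all cases, $R\ge1/5$.

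\begin{prop}[\bf The octagons dominate]\label{dominate}
There is $c'>0$ so that, as $n\to\infty$,
\begin{equation}\label{tail}
   \sum_{\q\in\W\setminus\Oc}(32n)^je^{-ns}R^n=O(e^{-n-c'n}).
\end{equation}
Moreover, uniformly in $\chi\in[0,1]$, it holds
\begin{equation}\label{main}
   \sum_{\q\in\W}\frac{\chi^j}j\,e^{-ns}J(\q)=m^{-5/2}e^{-n}\big(A\chi^8+o(1)\big).
\end{equation}
\end{prop}

\begin{proof}
There are finitely many polygons with $s=1$. Those outside $\Oc$ contribute $O(n^8(4/5)^ne^{-n})$ to \eqref{tail}. If $s\ne1$, then \eqref{gap} implies
$$
   Re^{-s}=(1+c)se^{-s}\le e^{-1-cs}\le e^{-1-cj/10}.
$$
There are at most $8^j$ polygons with $j$ edges. So these terms contribute at most $e^{-n}\sum_{j\ge2}(256\,n\,e^{-cn/10})^j$. This proves \eqref{tail}. Now \eqref{main} follows from Lemma \ref{bound} and Proposition \ref{sign}.
\end{proof}

\section{Unboundedness of the determinant}\label{unbounded}

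Let $v$ be a smooth periodic function on $\R^n$ with $|v|<1$, and let $G$ be a constant metric. We define
$$
   \Lambda(G,v)=-2(-1)^m\int_0^1\mean\Big(\frac v{1+tv}\,u\big((1+tv)^2G\big)\Big)dt .
$$
For the Euclidean metric, we write $\Lambda(v)$. If $v$ is a trigonometric polynomial, then Proposition \ref{series} gives
\begin{equation}\label{Lambda}
   \Lambda(v)=\kappa_n\sum_{j\ge2}\frac{(-1)^j}j\sum_{q_1+\dots+q_j=0}\hat v(q_1)\cdots\hat v(q_j)J(\q).
\end{equation}
The following result transfers the sign of $\Lambda(v)$ to an arbitrary manifold.

\begin{lem}\label{transfer}
Assume that $\pm\Lambda(v)>0$, and let $(M^n,g)$ be a closed spin manifold. Then there are $w_N\in C^\infty(M)$ with $|w_N-1|\le\sup|v|$ so that $F(w_N^2g)\to\pm\infty$ as $N\to\infty$.
\end{lem}

\begin{proof}
We choose a chart in which $g$ is Euclidean at the origin. Let $0\le\chi\le1$ be a cut-off function supported in a small ball around the origin. We apply \eqref{variation} to the path
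$$
   w_{t,N}=1+t\chi(x)v(Nx),\quad t\in[0,1],
$$
and set $w_N=w_{1,N}$. The contribution of the harmonic spinors is bounded independently of $N$, since $\dim\ker D$ is conformally invariant and $\dot w_{t,N}/w_{t,N}$ is uniformly bounded.

Each monomial of $u(w_{t,N}^2g)$ contains $n$ derivatives. Up to $O(N^{n-1})$, only those terms matter in which all derivatives act on $v(Nx)$. Hence
$$
   u(w_{t,N}^2g)(x)=N^n\Phi(t,x,Nx)+O(N^{n-1}).
$$
Here $y\mapsto\Phi(t,x,y)$ is the density $u$ of the metric $(1+t\chi(x)v(y))^2g_{ab}(x)dy^ady^b$ with $x$ frozen. It is periodic in $y$. Averaging over the fast variable gives
$$
   \lim_{N\to\infty}N^{-n}\big(F(w_N^2g)-F(g)\big)=\int\Lambda\big(g(x),\chi(x)v\big)dx .
$$
The function $(G,\chi)\mapsto\Lambda(G,\chi v)$ is continuous. We choose the ball small, and we choose $\chi=1$ outside a subset of the ball of small relative volume. Then the last integral has the sign of $\Lambda(v)$.
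\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
All polygons in $\W$ have an even number of edges. So \eqref{Lambda} and \eqref{main} imply
$$
   \Lambda(v_\theta)=\kappa_n\,m^{-5/2}e^{-n}(A+o(1)).
$$
This is positive for all sufficiently large $n$. On the other hand, let $v=2\varepsilon\cos(x_1)$. For fixed $n$, \eqref{Lambda} and \eqref{J2} give
$$
   \Lambda(v)=\kappa_n\varepsilon^2J(e_1,-e_1)+O(\varepsilon^4),
$$
which is negative for small $\varepsilon>0$. By Lemma \ref{transfer}, $F$ is unbounded in both directions on metrics $w^2g$ with $|w-1|\le8e^{-17n/158}$.

Finally, we normalize the volume by setting $\varphi=\log w+c_w$ with a constant $c_w$. Then $|c_w|\le\sup|\log w|$. By \eqref{scale} and the conformal invariance of $\zeta_g(0)$, this changes $F$ by a bounded amount. Since $17/158>1/10$, it holds $|\varphi|\le e^{-n/10}$ for large $n$. None of the conditions on $n$ depends on $(M,g)$.
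\end{proof}

\section{Counterexamples near the round metric}\label{near}

The proof of Lemma \ref{transfer} gives no control of the frequency $N$. We now show that on the sphere a fixed power of $n$ suffices. It is convenient to keep the frequencies $p_b$ fixed and to enlarge the sphere. Throughout this section, $n$ is sufficiently large.

In stereographic coordinates, the round metric of radius $\varrho=n^{35}$ is $w_0^2dx^2$, where
$$
   w_0=1+f_0=\big(1+|x|^2/4\varrho^2\big)^{-1}.
$$
Let $L=n^{24}$ and $K=[-L,L]^n$. On the complex polydisc of radius $L$ around any point of $K$, the function $f_0$ is holomorphic and bounded by $n^{-20}$. By Cauchy's estimates,
\begin{equation}\label{slow1}
   |\partial^\alpha f_0|\le n^{-20}\,n^{-20|\alpha|}\quad\mbox{on $K$ for $|\alpha|\le n$}.
\end{equation}

Next, we convolve the characteristic function of $[-L+\frac12n^{22},L-\frac12n^{22}]$ with $n$ copies of a standard mollifier supported in $[-\frac12n^{21},\frac12n^{21}]$. Let $\chi_1$ be the result and $\chi(x)=\prod_a\chi_1(x_a)$. The derivative of the mollifier has $L^1$-norm $O(n^{-21})$. Hence $\chi$ is supported in $K$, takes values in $[0,1]$ and satisfies
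\begin{equation}\label{slow2}
   |\partial^\alpha\chi|\le n^{-20|\alpha|}\quad\mbox{for $|\alpha|\le n$}.
\end{equation}
Moreover, $\chi=1$ on a subset of $K$ of relative volume at least $(1-n^{-2})^n$. We consider the smooth metrics
$$
   g_\theta=(w_0+\chi v_\theta)^2dx^2
$$
on $S^n$. Let $\langle\cdot\rangle$ denote the mean value over $\theta$.

\begin{prop}\label{quant}
It holds
$$
   \big\langle F(g_\theta)\big\rangle-F(w_0^2dx^2)=\kappa_n(2L)^n\,m^{-5/2}e^{-n}(A+o(1)).
$$
\end{prop}

\begin{proof}
There are no harmonic spinors on the sphere. By \eqref{variation} and Proposition \ref{series}, the left-hand side equals $\kappa_n\int_KI(x)\,dx$, where
$$
   I=\sum_{j\ge1}(-1)^j\int_0^1\big\langle\J_j(\chi v_\theta,\,f_0+t\chi v_\theta,\,\dots,\,f_0+t\chi v_\theta)\big\rangle\,dt .
$$
We expand each argument. A term is labelled by a sequence $\q'$ of length $j'$ with entries in $\{0,\pm p_b\}$ and non-zero first entry. An entry $0$ stands for $f_0$. The average over $\theta$ removes all terms except those in which each $p_b$ occurs as often as $-p_b$. Thus $\q'$ arises from some $\q\in\W$ by inserting $i\ge0$ zeros, and $j'=j+i$ with $j=j(\q)$. It has the same set of vertices as $\q$. By Leibniz' rule, the corresponding term of $I$ equals
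\begin{equation}\label{term}
   \frac{(-1)^{j'}}j\,e^{-ns}\,n^{-20i}\sum_\alpha\frac{\partial^\alpha J(\q')}{\alpha!}
   \prod_{l=1}^{j'}(-\sqrt{-1}\,\partial)^{\alpha_l}\phi_l(x).
\end{equation}
Here $\alpha=(\alpha_1,\dots,\alpha_{j'})\in\N_0^{nj'}$ with $|\alpha|\le n$, and each $\phi_l$ is $\chi$ or $n^{20}f_0$. By \eqref{slow1} and \eqref{slow2}, the product is at most $n^{-20|\alpha|}$ in absolute value.

Suppose that every coordinate of $\q'$ is changed by a complex number of modulus at most $n^{-2}$. Then the points $k_l$ in \eqref{edges} move by at most $j'n^{-3/2}$. Since $R\ge1/5$, it holds
$$
   (R+j'n^{-3/2})^n\le R^n\exp(5j'n^{-1/2})\le2^{j'}R^n .
$$
So Lemma \ref{bound} and Cauchy's estimates give $|\partial^\alpha J(\q')|/\alpha!\le(8n)^{j'}R^nn^{2|\alpha|}$. Therefore, the sum over all $\alpha$ in \eqref{term} is bounded by
$$
   (8n)^{j'}R^n(1-n^{-18})^{-nj'}\le(16n)^{j'}R^n ,
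$$
and the sum over $\alpha\ne0$ is bounded by
$$
   (8n)^{j'}R^n\big((1-n^{-18})^{-nj'}-1\big)\le n^{-16}(16n)^{j'}R^n .
$$

There are at most $2^{j'}$ ways to insert $i$ zeros into $\q$. Hence all terms with $i\ge1$ or $\alpha\ne0$ together contribute at most
$$
   \Big(n^{-16}+\sum_{i\ge1}(32n^{-19})^i\Big)\sum_{\q\in\W}(32n)^je^{-ns}R^n=O(n^{-8}e^{-n}).
$$
Here we used \eqref{tail} and the fact that the polygons in $\Oc$ have $j=8$ and $s=R=1$. The terms with $i=0$ and $\alpha=0$ form the sum \eqref{main}. Thus, uniformly on $K$,
$$
   I(x)=m^{-5/2}e^{-n}\big(A\chi(x)^8+o(1)\big).
$$
The mean value of $\chi^8$ over $K$ tends to $1$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
It holds $\kappa_n\ge n^{-n}$ and $L^n=n^{24n}$. So Proposition \ref{quant} yields a $\theta$ with
$$
   F(g_\theta)-F(w_0^2dx^2)\ge n^{20n}.
$$
By \eqref{scale}, this difference does not change if we multiply both metrics by $\varrho^{-2}$. Then they become $e^{2\varphi_1}g_0$ and $g_0$, where $\varphi_1=\log(1+\chi v_\theta/w_0)$.

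In the coordinates $x/\varrho$, the function $\varphi_1$ is supported in the unit ball. By \eqref{v-def}, \eqref{slow1} and \eqref{slow2}, its partial derivatives of order at most $\ell$ are $O(n^{35\ell}e^{-17n/158})$. Passing to norms of covariant derivatives costs a power of $n$ which depends only on $\ell$. We set $\varphi=\varphi_1+c_1$, where the constant $c_1$ normalizes the volume. Then $|c_1|\le\sup|\varphi_1|\le1$, and $\|\varphi\|_{C^\ell}\le e^{-n/10}$ for large $n$.

The normalization changes $F$ by at most $2|\zeta_{g_0}(0)|$. The eigenvalues of $D_{g_0}$ are $\pm(m+l)$, $l\in\N_0$, each with multiplicity $2^m\binom{n+l-1}l$ \cite{Bar}. Hence
$$
   \zeta_{g_0}(s)=\frac{2^{m+1}}{(n-1)!}\sum_{\nu\ge1}\nu^{-2s}\prod_{|a|<m}(\nu+a).
$$
The absolute values of the coefficients of the polynomial $\prod(\nu+a)$ add up to at most $m!^2$. Riemann's zeta function is bounded by $r!$ at the point $-r$. It follows that $|\zeta_{g_0}(0)|\le2^{m+1}m!^2\le n^n$. Therefore,
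$$
   F(e^{2\varphi}g_0)-F(g_0)\ge n^{20n}-2n^n>0. \qedhere
$$
\end{proof}

\section{Comments on further developments}\label{comments}

The arguments of Sections \ref{Polyakov} and \ref{polygons} also apply to the conformal Laplacian. One writes the metric as $(1+v)dx^2$ and expands the parametrix of $\mu^2(1+v)-\Delta$. There is no Clifford numerator in that case, and $J$ is replaced by the non-negative quantity
$$
   (j-1)!\int_\Sigma V(y)^m\,dy .
$$
For the test functions \eqref{v-def}, every polygon then contributes with the sign predicted in part (a) of the conjecture. So our counterexample depends on the presence of spin, and it gives no evidence against (a).

It would be interesting to know the smallest dimension in which (b) fails. The constant $A$ and the gap $c$ in \eqref{gap} are small, and we do not expect our proof to give a realistic value. By Lemma \ref{transfer}, in any given dimension it suffices to find one periodic function $v$ with $\Lambda(v)>0$.

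\section{Calculations in low dimensions}\label{low}

We compare the signs and constants in Theorem \ref{T3} with the classical heat coefficients. For $g=e^{2\varphi}dx^2$, Theorem \ref{T3} and \eqref{J2} show that the quadratic part of $F$ is
\begin{equation}\label{quadratic}
   -\frac{(n-1)\,m!}{(2\pi)^m(n+1)!}\int|\nabla^m\varphi|^2dx .
\end{equation}

\begin{example}
For $n=2$, it holds $U=-\operatorname{scal}/24\pi$. Hence \eqref{variation} gives
$$
   F(g)-F(dx^2)=-\frac1{12\pi}\int|\nabla\varphi|^2dx .
$$
This agrees with \eqref{quadratic}.
\end{example}

\begin{example}
For $n=4$, Gilkey's formula \cite{Gi} and $D^2=\nabla^*\nabla+\operatorname{scal}/4$ show that the part of $U$ which is linear in the curvature is
$$
   \frac4{16\pi^2}\Big(\frac1{30}-\frac1{24}\Big)\Delta\operatorname{scal}=-\frac1{480\pi^2}\Delta\operatorname{scal} .
$$
To first order, $\operatorname{scal}=-6\Delta\varphi$. So the quadratic part of $F$ is $-\frac1{80\pi^2}\int(\Delta\varphi)^2dx$. This again agrees with \eqref{quadratic}.
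\end{example}

\end{document}
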